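# The effective Bogomolov conjecture for tori and abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the lower bound for the essential minimum conjectured by David–Philippon and Amoroso–David, with no logarithmic loss. The proof applies to tori and, unconditionally, to abelian varieties. The constant depends only on the dimension, and polynomially. As a consequence, Lehmer's conjecture holds for all irreducible integer polynomials whose Newton polytope has dimension at least two.

## 1. Introduction

Varieties are irreducible and defined over $\overline{\mathbb Q}$. A *coset* is a translate of a connected algebraic subgroup. A subvariety is *transverse* if it lies in no proper coset. Given a height $h$, the *essential minimum* $\mu(V)$ is the infimum of the $\eta$ for which $\{x\in V:h(x)\le\eta\}$ is Zariski dense in $V$. All constants implied by $\ll$ and $\gg$ are absolute and effective.

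**Theorem 1.** *Let $V$ be a subvariety of either*

* *the torus $\mathbb G_m^N\subset\mathbb P^N$, with the Weil height, or*
* *an abelian variety with an ample symmetric line bundle and its Néron–Tate height.*

*Suppose that $V$ is not a coset. Let $B$ be the smallest coset containing $V$, and put $n=\dim B$ and $k=n-\dim V$. Let $\omega$ be the least degree of an effective divisor of $B$ containing $V$. Then*
$$\mu(V)\gg n^{-\kappa}\max\left\{\frac{\deg B}{\omega},\ \Big(\frac{\deg B}{\deg V}\Big)^{1/k}\right\},$$
*with $\kappa=26$ for tori and $\kappa=37$ for abelian varieties.*

The dependence on $\omega$ and $\deg V$ is optimal, as the components of $[\ell]^{-1}V$ show. We have not optimized $\kappa$.

For a continuous, positively homogeneous function $g$ on $\mathbb R^n$ and $x\in(K^\times)^n$, with $K$ a number field, put
$$h_g(x)=\sum_v n_v\,g(\log|x_1|_v,\dots,\log|x_n|_v),\qquad n_v=\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}.$$
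If $g$ is the support function of a polytope $Q$, this is the $Q$-height $h_Q$ of Sombra [So]. It is monotone, Minkowski-linear and translation invariant in $Q$. We write $\mu_Q$ for its essential minimum. Theorem 1 follows from a statement in which no degree appears.

**Theorem 2.**

*(a) If a nonzero Laurent polynomial with Newton polytope $Q$ vanishes on a transverse $V\subset\mathbb G_m^n$, then $\mu_Q(V)\gg n^{-24}$.*

*(b) Let $L$ be an ample symmetric $\mathbb Q$-line bundle on an abelian variety of dimension $n$, and let $D$ be an effective divisor with $L-D$ nef. If $D$ contains a transverse $V$, then $\mu_L(V)\gg n^{-36}$.*

Let $m(F)$ denote the logarithmic Mahler measure.

**Theorem 3.** *There is an absolute constant $c>0$ such that, for every $n$, every irreducible $F\in\mathbb Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ whose Newton polytope has dimension at least two satisfies $m(F)\ge c$.*

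### Previous results

**Tori.** The bound in terms of $\deg V$ was conjectured by David and Philippon [DP99]. The bound in terms of $\omega$ is Conjecture 1.2 of Amoroso and David [AD03]; see also [PS, §1]. Amoroso and David proved it for transverse $V$ up to a power of $\log 3\omega$. Amoroso and Viada [AV] reduced that power and made the constants explicit. Likewise, the known general bounds in the setting of Theorem 3 decay like a power of $\log\deg F$ [AD00].

**Abelian varieties.** Here the statement is known as the effective Bogomolov problem [CL, Conj. 3.8].

* David and Philippon [DP02] proved an unconditional bound involving a large power of $\deg V$.
* Galateau [Ga] obtained the conjectured order up to a power of the logarithm, assuming a positive density of primes of ordinary reduction. In both of these results the constant depends on the abelian variety.
* Gao, Ge and Kühne [GGK] proved a bound that is uniform in the abelian variety, with unspecified dependence on the dimension and degree. Lin, Lu and Yap [LLY] recently gave another proof.
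* Yu, Yuan and Zhou [YYZ] obtained explicit uniform bounds for curves in their own Jacobians.

Theorem 1 removes the logarithms, the hypothesis on ordinary primes, and the dependence on the abelian variety. We do not recover the factor in [GGK] that grows with the Faltings height, and we do not bound the exceptional set of small points. Lehmer's problem in one variable is not settled here.

### Method

Sombra [So] uses a dense set of small points and Zhang's theorem on successive minima to bound the arithmetic intersection numbers attached to a polytope. He then applies the arithmetic Bézout theorem and removes its error term by dilating the polytope. We use the same scheme in §3 to reduce to a curve. In §5 we apply its first step on that curve to all symmetric polytopes at once.

The arithmetic Hodge index theorem turns these bounds into estimates for a measure on the curve. The main new step is to show that this measure is almost stationary under a suitable heat flow, with errors that are summable over all scales. The measure is therefore equidistributed down to the scale dictated by the height, so it cannot be supported on a divisor of small degree.

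Perturbing a metric by a test function goes back to Szpiro, Ullmo and Zhang [SUZ]. Estimates by Dirichlet energy appear in Favre and Rivera-Letelier [FR]. Our use of the square of the curve in §6 is inspired by work of Ullmo, Zhang and Wilms on the Bogomolov conjecture.

## 2. Arithmetic tools

We use adelic $\mathbb Q$-line bundles [Zh], with nefness as in [YZ]. Intersection numbers are normalized to be independent of the number field. Intersection numbers of nef bundles are nonnegative, and pullbacks of nef bundles are nef. The canonical metrics on the toric bundle $L_Q$ of a lattice polytope, and on an ample symmetric bundle on an abelian variety, are nef. They give $h_Q$ and the Néron–Tate height.

We use three known results, for a projective variety $Y$ of dimension $d$.

**(Z)** [Zh, Thm. 1.10] If $\bar L$ is nef and $L$ is ample, then
$$\mu_{\bar L}(Y)\le \bar L^{d+1}/L^d\le(d+1)\,\mu_{\bar L}(Y).$$

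**(I)** [CT] If $\bar M,\bar L$ are nef and $f$ is a nonzero section of $M$, then
$$\bar M\cdot\bar L^d=\bar L^d\cdot\operatorname{div}f-\sum_v n_v\int\log\|f\|_v\;c_1(\bar L)_v^d .$$
Each $c_1(\bar L)_v^d$ is a positive measure of mass $L^d$.

**(H)** (Faltings, Hriljac, Moriwaki, Yuan–Zhang [YZ, Thm. 1.3]) Let $Y$ be smooth, $\bar Z$ a difference of nef bundles, and $\bar N$ nef with $N$ big. If $Z\cdot N^{d-1}=0$, then $\bar Z^2\cdot\bar N^{d-1}\le0$.

We work over a totally imaginary number field, large enough to define all the objects involved. Choose one embedding $\sigma$ from each conjugate pair and put $Y_\infty=\bigsqcup_\sigma Y_\sigma(\mathbb C)$. **An integral over $Y_\infty$ means the average over $\sigma$ of the integrals over $Y_\sigma(\mathbb C)$.** This agrees with the weights $n_v$.

Put $d^c=\frac{i}{2\pi}(\bar\partial-\partial)$. On a curve, $d^c=\frac1{2\pi}{*d}$, and for a real 1-form $\alpha$ we put $\|\alpha\|_2^2=\frac1{2\pi}\int\alpha\wedge*\alpha$.

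Let $Y$ be a surface and $\Phi$ a smooth real function on $Y_\infty$. Apply (H) after multiplying the archimedean metrics of $\bar Z$ by $e^{-t\Phi}$. This gives a quadratic polynomial in $t$ that is nowhere positive, so
$$\Big(\int\Phi\,c_1(\bar Z)c_1(\bar N)\Big)^2\le(-\bar Z^2\cdot\bar N)\int d\Phi\wedge d^c\Phi\wedge c_1(\bar N).\tag{1}$$
On a curve the same inequality holds with $\bar N$ omitted.

**Lemma 4.** *Let $\bar M,\bar M'$ be nef of degree one on a smooth projective curve. Suppose that at infinitely many points both heights are at most $\eta$. Then $\bar M\cdot\bar M'\le4\eta$, and for smooth real $\psi$,*
$$\Big|\int\psi\,\big(c_1(\bar M)-c_1(\bar M')\big)\Big|\le\sqrt{8\eta}\,\|d\psi\|_2 .$$

*Proof.* By nefness and (Z),
$$-(\bar M-\bar M')^2\le2\bar M\cdot\bar M'\le(\bar M+\bar M')^2\le8\eta.$$
Now apply (1) to $\bar Z=\bar M-\bar M'$. ∎

## 3. Reduction to curves

Let $G$ be $\mathbb G_m^n$ or an abelian variety of dimension $n$. In the toric case, let $(\bar G,L)$ be the polarized toric variety of an $n$-dimensional lattice polytope. In the abelian case, let $\bar G=G$ and let $L$ be ample and symmetric. Multiplication by $\ell$ is a finite endomorphism of $\bar G$, and $[\ell]^*\bar L=q\bar L$, where $q=\ell$ or $q=\ell^2$ respectively.

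**Lemma 5.** *Let $V\subset G$ be transverse of dimension $d$, and let $\eta>(d+1)\mu(V)$. Then $V$ contains a transverse curve $C$ with $\mu(C)<\eta$.*

*Proof.* We may assume that $d\ge2$ and that $L$ is very ample. Fix a basis $(f_i)$ of $H^0(\bar G,L)$. The sections $f_\zeta=\sum\zeta_if_i$, where the $\zeta_i$ are roots of unity, are Zariski dense in $H^0(\bar G,L)$. They satisfy
$$\sum_vn_v\log\sup\|f_\zeta\|_v\le c_0$$
with $c_0$ independent of $\zeta$. The same bound holds for the sections $[\ell]^*f_\zeta$ of $qL$.

Let $\tilde V$ be the normalization of the closure of $V$ in $\bar G$. The linear system $[\ell]^*|L|$ defines a finite morphism on $\tilde V$. By Bertini's theorem, $d-1$ general members intersect properly in an irreducible curve $\tilde C$ that is not contained in the boundary. We choose these members of the form $[\ell]^*f_\zeta$, and let $C\subset V$ be the resulting curve.

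Each cut multiplies the degree by $q$. By (I), it increases the ratio of height to degree by at most $c_0/q$. Applying (Z) to $\tilde V$ and to $\tilde C$ gives
$$\mu(C)\le(d+1)\mu(V)+(d-1)c_0/q,$$
which is less than $\eta$ for large $\ell$. It remains to check transversality.

In the toric case, a general $\tilde C$ meets every boundary divisor of $\tilde V$ at a point lying on no other boundary divisor. A nontrivial character is nonconstant on $V$, so it vanishes along some boundary divisor. It therefore vanishes at a point of $\tilde C$, and is nonconstant on $C$.

In the abelian case, let $M$ be the pullback of a very ample bundle on a nonzero quotient of $G$. Since $V$ is transverse, $M|_{\tilde V}$ is represented by a nonzero effective divisor. Hence $M\cdot L^{d-1}\cdot\tilde V>0$ and $M\cdot\tilde C>0$. So $C$ is not contracted by the quotient map. ∎

## 4. Equidistribution at the optimal scale

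Fix a transverse curve $C\subset G$ and $0<\varepsilon\le1$. In §§4–6 we are in one of two settings.

**Toric setting.** We are given a Euclidean norm $\|\cdot\|$ on $\mathbb R^n$, extended to a Hermitian norm on $\mathbb C^n$. The curve $C$ has infinitely many points with $h_{\|\cdot\|}\le\varepsilon$. We write $x=\exp(u+i\theta)$, with $u\in\mathbb R^n$ and $\theta\in T=(\mathbb R/2\pi\mathbb Z)^n$. Put $\gamma=5$.

**Abelian setting.** We are given an ample symmetric $\mathbb Q$-line bundle $L$, and $\|\cdot\|^2$ is its Riemann form at each $\sigma$. The curve $C$ has infinitely many points with $\hat h_L\le\varepsilon^2$. We put $T=G_\sigma(\mathbb C)$, $u=0$ and $\theta=x$. Put $\gamma=4$.

Let $T_\infty$ be the disjoint union over $\sigma$ of these compact tori. Let $\operatorname{vol}$ be the average of their Haar probability measures. Let $\xi$ be a standard Gaussian vector in the real Euclidean space $(\operatorname{Lie}T,\|\cdot\|)$.

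**Proposition 6.** *There is a probability measure $\nu$ on $C_\infty$, giving equal mass to each $\sigma$, such that*
$$\int\|u\|\,d\nu\le4n\varepsilon\tag{2}$$
*and, for every Borel function $\varphi:T_\infty\to[0,1]$,*
$$\Big|\int\mathbb E\,\varphi(\theta+\xi)\,d\nu-\int\varphi\,d\!\operatorname{vol}\Big|\ll n^\gamma\varepsilon^{1/4}.$$

In §§5–6 we construct $\nu$, prove (2), and choose linear coordinates $z_1,\dots,z_n$ on $\operatorname{Lie}G_\sigma(\mathbb C)$ in which
$$\|z\|^2=\sum_j|z_j|^2/r_j^2,\qquad 0<r_1\le\dots\le r_n.$$
The $r_j$ will not depend on $\sigma$. In the toric setting the change of coordinates is real, and $z_j=u_j+i\theta_j$. Put $r_{n+1}=\infty$, and for $t\ge0$ put
$$s_j=\sqrt{r_j^2+t^2},\qquad s=s_1,\qquad\|z\|_{(t)}^2=\sum_j|z_j|^2/s_j^2 .$$

Let $\varphi_t$ be the convolution of $\varphi$ with the standard Gaussian of $\|\cdot\|_{(t)}$ on $\operatorname{Lie}T$. It has the following properties.

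* We have $\varphi_0(\theta)=\mathbb E\,\varphi(\theta+\xi)$.
* As $t\to\infty$, $\varphi_t$ tends uniformly on each torus to the mean of $\varphi$.
* We have $\partial_t\varphi_t=t\Delta\varphi_t$, where $\Delta=\sum\partial_{\theta_j}^2$ or $\Delta=4\sum\partial_{z_j}\partial_{\bar z_j}$ respectively.
* The derivatives of $\varphi_t$ of order at most three have operator norm $\ll1$ with respect to $\|\cdot\|_{(t)}$. This follows by differentiating the Gaussian kernel in one direction and polarizing.

Fix a smooth nonincreasing function $\rho$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Put $\chi_t=\rho(\|u\|_{(t)}^2)$, so that $\chi_t=1$ in the abelian setting.

The main estimate, proved in §§5–6, is that for all $t>0$ and all $a\in\{1,\dots,n\}$ with $r_a<r_{a+1}$,
$$\Big|\int\chi_t\,\Delta\varphi_t\,d\nu\Big|\ll\frac{n^{\gamma-1}}{s^2}\left(\sqrt{\frac{\varepsilon r_a}{s}}+\sqrt{\frac{s}{r_{a+1}}}\right).\tag{3}$$

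*Proof of Proposition 6, assuming (2) and (3).* Differentiate $\int\chi_t\varphi_t\,d\nu$ and integrate over $t\in(0,\infty)$. Since $\chi_t$ increases to $1$, the term containing $\partial_t\chi_t$ contributes at most
$$\int(1-\chi_0)\,d\nu\le\sqrt2\int\|u\|\,d\nu\ll n\varepsilon.$$
The same quantity bounds the effect of dropping $\chi_0$ at $t=0$.

For the other term, apply (3) with the largest $a$ such that $r_a\sqrt\varepsilon\le s$. Such an $a$ exists because $s\ge r_1$, and it satisfies $s<r_{a+1}\sqrt\varepsilon$. Since $t\,dt=s\,ds$, the contribution is
$$\ll n^{\gamma-1}\sum_{a=1}^n\left(\int_{r_a\sqrt\varepsilon}^\infty\sqrt{\frac{\varepsilon r_a}{s}}\,\frac{ds}s+\int_0^{r_a\sqrt\varepsilon}\sqrt{\frac s{r_a}}\,\frac{ds}s\right)=4n^\gamma\varepsilon^{1/4}.\qquad∎$$

## 5. The main estimate for tori

Let $X^\circ$ be the normalization of $C$, and $X$ its smooth compactification. For $p\in X\setminus X^\circ$ put
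$$w_p=-(\operatorname{ord}_px_1,\dots,\operatorname{ord}_px_n).$$
These vectors are nonzero and sum to zero. They span $\mathbb R^n$ because $C$ is transverse.

### Coordinates and the measure

We use the classical isotropic position of Petty and Lewis. Let $|\cdot|$ be the standard Euclidean norm. The function
$$A\mapsto\log|\det A|-\sum_p|Aw_p|$$
attains a maximum on $\mathrm{GL}_n(\mathbb R)$. Use a maximizer as a change of coordinates on $u$, $\theta$ and the $w_p$. The vanishing of the derivative then reads
$$\sum_p\frac{w_pw_p^{\mathsf T}}{|w_p|}=\mathrm{Id}.\tag{4}$$
A further orthogonal change preserves (4) and diagonalizes $\|\cdot\|$. This defines the $z_j$ and $r_j$. From (4) and Cauchy–Schwarz,
$$\sum_p|w_p|=n,\qquad1\le\sum_p|w_{p,j}|\le\sqrt n .$$

Each $u_j$ is a nonconstant harmonic function on $X^\circ_\infty$, and $*du_j=d\theta_j$. Let $\Gamma$ be a convex function on $\mathbb R$ that is affine near $\pm\infty$. Stokes' theorem gives
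$$\int_{X^\circ_\infty}dd^c\,\Gamma(u_j)=\tfrac12\big(\Gamma'(+\infty)-\Gamma'(-\infty)\big)\sum_p|w_{p,j}| .$$
Taking $\Gamma''=\mathbf 1_{[-s_j,s_j]}$, we obtain
$$\big\|\mathbf 1_{\{|u_j|\le s_j\}}\,du_j\big\|_2^2\le\sqrt n\,s_j.\tag{5}$$

For a nonzero seminorm $g$ on $\mathbb R^n$, put
$$d_g=\sum_pg(w_p)>0,\qquad\nu_g=d_g^{-1}\,dd^cg(u).$$
This is a positive measure on $X^\circ_\infty$. We define $\nu=\nu_{|u_1|}$. Taking $\Gamma=|\cdot|$ above shows that $\nu$ is a probability measure giving equal mass to each $\sigma$.

### Comparing seminorms

**Lemma 7.** *Let $g,g'$ be nonzero seminorms such that $g/d_g$ and $g'/d_{g'}$ are at most $\lambda\|\cdot\|$. Then, for real $\psi\in C_c^\infty(X^\circ_\infty)$,*
$$\int g(u)\,d\nu_{g'}\le4\lambda\varepsilon\,d_g,\qquad\Big|\int\psi\,d(\nu_g-\nu_{g'})\Big|\le\sqrt{8\lambda\varepsilon}\,\|d\psi\|_2 .$$

*Proof.* Suppose first that $g$ is the support function of a centrally symmetric lattice polytope $Q$, in the original coordinates, and similarly for $g'$. Let $\bar M_g$ be the pullback of $\mathcal O(1)$, with the maximum metric at every place, under the map $x\mapsto(x^m)_{m\in Q\cap\mathbb Z^n}$.

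This is a nef bundle on $X$ with height $h_g$. Its section $f$ indexed by $m=0$ has divisor $\sum g(w_p)\,p$, and
$$-\log\|f\|_v=g(\log|x|_v)\ge0.$$
Hence $\deg M_g=d_g$, and $c_1(\bar M_g)=dd^cg(u)$ on $X^\circ_\infty$. All the terms in (I) are nonnegative, so
$$\int g(u)\,dd^cg'(u)\le\bar M_g\cdot\bar M_{g'}.$$
Both assertions now follow from Lemma 4, applied to $\bar M_g/d_g$ and $\bar M_{g'}/d_{g'}$ with $\eta=\lambda\varepsilon$.

The assertions are invariant under dilation, so they hold for rational polytopes. Every seminorm is a limit, uniformly on the unit sphere, of support functions of symmetric rational polytopes. Along such a sequence the degrees converge, the hypothesis holds with $\lambda+o(1)$, and the measures converge weakly on $X^\circ_\infty$. Both inequalities pass to the limit, the first by lower semicontinuity. ∎

Take $g=\|\cdot\|$ and $g'=|u_1|$. Then $d_g\le n/r_1$ and $g'/d_{g'}\le r_1\|\cdot\|$. So Lemma 7 applies with $\lambda=n/d_g$, which proves (2).

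**Lemma 8.** *Fix $j\le a$. There is a Borel function $b$ of $u$, with $|b|\le1$, such that for every $k\le a$ the function $g_k=b\,u_k$ is Lipschitz in $u$ and satisfies*
$$\|dg_k-b\,du_k\|_2\le2\sqrt{n\varepsilon r_a},\tag{6}$$
$$\Big|\int\psi\,dd^cg_k-\delta_{jk}\int\psi\,d\nu\Big|\ll n\sqrt{\varepsilon r_a}\,\|d\psi\|_2\qquad(\psi\in C_c^\infty(X^\circ_\infty)).\tag{7}$$

*Proof.* Let $U$ and $W_p$ be the vectors formed by the first $a$ coordinates of $u$ and $w_p$. Note that $|U|\le r_a\|u\|$. By (4),
$$\Sigma:=\sum_{W_p\ne0}\frac{W_pW_p^{\mathsf T}}{|W_p|}\ \ge\ \mathrm{Id}_a .$$
So $y=\Sigma^{-1}e_j$ has $|y|\le1$. Put $b=\langle y,U\rangle/|U|$, with $b=0$ where $U=0$. Then
$$\sum_pg_k(w_p)=(\Sigma y)_k=\delta_{jk}.$$

We have $g_k=P(U)/|U|$, where $P$ is a quadratic form with $|P(U)|\le|U|^2$. For orthonormal vectors $U,U'$, the Hessian of $g_k$ at $U$ in the direction $U'$ is $2P(U')-P(U)\ge-3$. The corresponding Hessian of $|U|$ is $1$. By homogeneity, the radial direction lies in the kernel of both Hessians. Hence $g_k+4|U|$ is a seminorm, lying between $3|U|$ and $5|U|$.

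For $g=g_k+4|U|$ and for $g=4|U|$ we have $1\le d_g\le5n$. Apply Lemma 7 to each of these, with $g'=|u_1|$ and $\lambda=5r_a$. Multiplying by $d_g$ and subtracting gives (7).

The set $\{U=0\}$ has area zero in $X^\circ_\infty$. Off this set, $dg_k-b\,du_k=u_k\,db$. Since $U$ is harmonic, in a local holomorphic coordinate we have
$$|U|\,\nabla^2|U|=|U|^2\,\big|\nabla(U/|U|)\big|^2\ge u_k^2\,|\nabla b|^2,$$
where $\nabla^2$ is the Laplacian. Therefore
$$\|u_k\,db\|_2^2\le\int|U|\,dd^c|U|\le4n\varepsilon r_a .$$
The last step is Lemma 7 with $g=g'=|U|$ and $\lambda=r_a/d_g$, together with $d_g\le n$. This proves (6). ∎

### Proof of (3)

For $j>a$ we have the pointwise bound
$$|\partial_{\theta_j}^2\varphi_t|\ll s_j^{-2}\le s^{-2}\sqrt{s/r_{a+1}}.$$

Now fix $j\le a$ and put $\Psi=s_j\chi_t\,\partial_{\theta_j}\varphi_t$. This function is supported in the compact set where $|u_l|\le s_l$ for all $l$. Its Hessian has operator norm $\ll1$ with respect to $\|\cdot\|_{(t)}$. Denote its partial derivatives on $G(\mathbb C)$ by subscripts, and restrict them to the curve. By (5),
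$$\|d\Psi_{u_k}\|_2+\|d\Psi_{\theta_k}\|_2\ll\frac1{s_k}\Big(\sum_l\frac{\sqrt n\,s_l}{s_l^2}\Big)^{1/2}\le\frac{n^{3/4}}{s_k\sqrt s}.\tag{8}$$

Multiply the identity $d(d\Psi)=0$ by the function $b$ of Lemma 8 and integrate:
$$0=\sum_{k=1}^n I_k,\qquad I_k=\frac1{2\pi}\int\big(d\Psi_{u_k}\wedge b\,du_k+d\Psi_{\theta_k}\wedge*(b\,du_k)\big).$$

For $k>a$, Cauchy–Schwarz with (5) and (8) gives $|I_k|\ll n/\sqrt{s\,s_k}$.

For $k\le a$, replace $b\,du_k$ by $dg_k$, with an error controlled by (6). Stokes' theorem gives
$$\int d\Psi_{u_k}\wedge dg_k=0,\qquad\frac1{2\pi}\int d\Psi_{\theta_k}\wedge*dg_k=-\int\Psi_{\theta_k}\,dd^cg_k .$$
By (6), (7) and (8),
$$\Big|I_k+\delta_{jk}\int\Psi_{\theta_k}\,d\nu\Big|\ll n^{7/4}\sqrt{\varepsilon r_a}\,s^{-3/2}.$$

Summing over $k$, we find
$$\Big|\int\Psi_{\theta_j}\,d\nu\Big|\ll\frac{n^3}{s}\left(\sqrt{\frac{\varepsilon r_a}s}+\sqrt{\frac s{r_{a+1}}}\right).$$
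Since $\Psi_{\theta_j}=s_j\chi_t\,\partial_{\theta_j}^2\varphi_t$ and $s_j\ge s$, summing over $j$ proves (3) with $\gamma=5$. ∎

## 6. The main estimate for abelian varieties

### Coordinates and the measure

We use standard facts on Riemann forms and the Rosati involution [BL, Chs. 2, 5, 11]. Let $X$ be the normalization of $C$, and $(J,\Theta)$ its Jacobian. The induced homomorphism $\pi:J\to G$ is surjective because $C$ is transverse. Put
$$\alpha=\pi\,\phi_\Theta^{-1}\,\hat\pi\,\phi_L\in\operatorname{End}(G)\otimes\mathbb Q.$$

At every $\sigma$, this is $\pi$ composed with its adjoint for the two Riemann forms. The Riemann form of $\Theta$ is dual to the form $\frac i2\int\beta\wedge\bar\beta'$ on holomorphic differentials. So, in coordinates $y_j$ orthonormal for $L$, the matrix of $\alpha$ is the positive definite matrix
$$\Big(\tfrac i2\int_{X_\sigma}dy_j\wedge d\bar y_k\Big)_{j,k}.$$

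Write its eigenvalues as $r_1^{-2}\ge\dots\ge r_n^{-2}$. Each taken twice, they are the roots of the rational characteristic polynomial of $\alpha$, so they do not depend on $\sigma$. Choose the $y_j$ to diagonalize $\alpha$, and put $z_j=r_jy_j$. Then
$$\tau_{jk}:=\tfrac i2\,dz_j\wedge d\bar z_k\big|_X\qquad\text{satisfies}\qquad\int_{X_\sigma}\tau_{jk}=\delta_{jk}.$$
By Cauchy–Schwarz, each $\tau_{jk}$ has total variation at most one.

For $f\in\mathbb Q[t]$, the Rosati-symmetric element $f(\alpha)$ defines a symmetric $\mathbb Q$-line bundle $L_f$. Its Riemann form at every $\sigma$ is $\sum_j f(r_j^{-2})|y_j|^2$. Give $L_f$ its canonical metric, and extend the construction linearly to $f\in\mathbb R[t]$.

When $r_a<r_{a+1}$, choose $f$ with $f(r_j^{-2})=r_j^2$ for $j\le a$ and $f(r_j^{-2})=0$ for $j>a$. Call the resulting class $\bar M_a$. Its curvature on $X$ is
$$\omega_a=\sum_{j\le a}\tau_{jj},$$
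which has mass $a$. Since $r_a^2L-M_a$ is nef, we have $\hat h_{M_a}\le r_a^2\hat h_L$. So at our infinitely many small points,
$$\hat h_{M_a}\le\eta:=\varepsilon^2r_a^2 .$$

The class $\bar M_a$ is a limit, in a fixed finite-dimensional space, of canonically metrized ample rational classes. The inequalities of §2 therefore apply to it by continuity.

Let $a_1$ be the multiplicity of $r_1$, and put $\nu=\omega_{a_1}/a_1$. Condition (2) is trivial, since $u=0$.

**Lemma 9.** *Suppose $r_a<r_{a+1}$ and $j,k\le a$. For smooth $\psi:X_\infty\to[-1,1]$,*
$$\Big|\int\psi\,\tau_{jk}-\delta_{jk}\int\psi\,d\nu\Big|\ll\big(n^3\eta\,\|d\psi\|_2^2\big)^{1/4}.$$

*Proof.* By Lemma 4,
$$\Big|\int\psi\,\frac{\omega_a}{a}-\int\psi\,d\nu\Big|\le\min\big(2,\sqrt{8\eta}\,\|d\psi\|_2\big)\ll\big(\eta\|d\psi\|_2^2\big)^{1/4}.$$
It remains to bound $\int\psi\,\tau^0_{jk}$, where $\tau^0_{jk}=\tau_{jk}-\delta_{jk}\omega_a/a$. This form vanishes if $a=1$, so assume $a\ge2$.

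On $X\times X$, put $\bar S=p_1^*\bar M_a+p_2^*\bar M_a$. Let $\bar N$ and $\bar N'$ be the pullbacks of $\bar M_a$ under the sum and difference maps to $G$. These three classes are nef, and $\bar N+\bar N'=2\bar S$. Put
$$\bar Z=\bar N-(1-1/a)\bar S.$$

Mark coordinates and forms on the second factor by primes. Then $c_1(\bar S)=\omega_a+\omega_a'$ and $c_1(\bar N)=c_1(\bar S)+\beta$, where
$$\beta=\tfrac i2\sum_{j\le a}(dz_j\wedge d\bar z_j'+dz_j'\wedge d\bar z_j).$$
On a product of curves we have $\beta\wedge c_1(\bar S)=0$ and $\beta^2=-2\sum_{j,k\le a}\tau_{jk}\wedge\tau_{kj}'$. Hence
$$c_1(\bar Z)\,c_1(\bar N)=\beta^2+\frac2a\,\omega_a\wedge\omega_a'=-2\sum_{j,k\le a}\tau^0_{jk}\wedge(\tau^0_{kj})'.\tag{9}$$

In particular $Z\cdot N=0$. Also $N^2=2a^2-2a>0$, so $N$ is big and (1) applies. (For the rational approximations to $M_a$, replace $1-1/a$ by $N^2/(N\cdot S)$. This preserves $Z\cdot N=0$ and has the correct limit.)

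Pairs of small points are Zariski dense in $X\times X$, and $S^2=2a^2$. So (Z) gives $\bar S^3\le12a^2\eta$. By nefness,
$$-\bar Z^2\cdot\bar N\le2\,\bar N^2\cdot\bar S\le8\,\bar S^3\le96a^2\eta .$$

Take $\Phi(x,x')=\psi(x)\psi(x')$. Since $c_1(\bar N)\le2c_1(\bar S)$ and $|\psi|\le1$,
$$\int d\Phi\wedge d^c\Phi\wedge c_1(\bar N)\le4a\,\|d\psi\|_2^2 .$$
Now (1) and (9) give
$$\Big(\operatorname{avg}_\sigma\sum_{j,k\le a}\Big|\int_{X_\sigma}\psi\,\tau^0_{jk}\Big|^2\Big)^2\le96\,a^3\eta\,\|d\psi\|_2^2 .$$
The lemma follows by Cauchy–Schwarz in $\sigma$. ∎

### Proof of (3)

Put $\varphi_{jk}=\partial_{z_j}\partial_{\bar z_k}\varphi_t$. On $X$, the form $\sum\varphi_{jk}\tau_{jk}=\frac i2\partial\bar\partial\varphi_t$ is exact. Therefore
$$\frac14\int\Delta\varphi_t\,d\nu=\sum_{j,k}\Big(\delta_{jk}\int\varphi_{jk}\,d\nu-\int\varphi_{jk}\,\tau_{jk}\Big).$$

A term with $\max(j,k)>a$ is $\ll1/(s_js_k)\le s^{-2}\sqrt{s/r_{a+1}}$.

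For $j,k\le a$, let $\psi$ be the real or imaginary part of $s^2\varphi_{jk}$. The bounds on the derivatives of $\varphi_t$ give
$$|\psi|\ll1,\qquad\|d\psi\|_2^2\ll\sum_ls_l^{-2}\int\tau_{ll}\le n/s^2 .$$
By Lemma 9, such a term is $\ll n\,s^{-2}\sqrt{\varepsilon r_a/s}$. There are $n^2$ terms, so (3) holds with $\gamma=4$. ∎

This completes the proof of Proposition 6.

## 7. Proof of Theorem 2

We first show that most of the compact torus $T$ lies at a definite distance from a divisor.

**Lemma 10.** *Let $D$ be an effective divisor on $G(\mathbb C)$ and $\|\cdot\|_0$ a Hermitian norm on the Lie algebra. Assume one of the following.*

* *$G$ is a torus, $\|\cdot\|_0$ extends a Euclidean norm on $\mathbb R^n$, and $D=\operatorname{div}F$, where every exponent $m$ of $F$ satisfies $\langle m,u\rangle\le\|u\|_0$ for all $u\in\mathbb R^n$.*
* *$G$ is abelian, and the Riemann form of $D$ satisfies $H_D(z,z)\le\|z\|_0^2$.*

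*Let $\Omega\subset T$ be the set of points within distance $r=1/(66n)$ of $D$, for the invariant metric defined by $\|\cdot\|_0$. Then $\operatorname{vol}\Omega\le1/4$.*

*Proof.* Let $f$ be the entire function $F\circ\exp$, or a normalized theta function of $D$. Put $R_0=2enr<1/12$. Let $\mathcal J(z)$ be the mean of $\log|f|$ on the sphere of radius $R_0$ about $z$, minus $\log|f(z)|$.

Jensen's formula [De, Ch. III] states that
$$\mathcal J(z)=\int_0^{R_0}\vartheta(z,\tau)\,\frac{d\tau}\tau\ \ge0.$$
Here $\vartheta(z,\tau)$ is the volume of $\operatorname{div}f$ in the ball of radius $\tau$ about $z$, divided by the volume of a ball of radius $\tau$ in $\mathbb C^{n-1}$.

Suppose $f$ has a zero within distance $r$ of $z$. Lelong's inequality, applied to the ball of radius $\tau-r$ about that zero, gives
$$\vartheta(z,\tau)\ge(1-r/\tau)^{2n-2}\ge1/e\qquad\text{for }\tau\ge2nr.$$
Hence $\mathcal J\ge1/e$ on $\Omega$. It suffices to show that the mean of $\mathcal J$ over $T$ is at most $R_0$, for then $\operatorname{vol}\Omega\le eR_0<1/4$.

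In the toric case, consider the Ronkin function
$$\mathcal R(u)=\int_T\log|f(u+i\theta)|\,d\!\operatorname{vol}.$$
It is convex and at most $\|u\|_0$ plus a constant. Thus $\mathcal R(u)-\mathcal R(0)\le\|u\|_0$, which gives the claim.

In the abelian case, $\log|f|-\frac\pi2H_D(z,z)$ is periodic and integrable. So $\mathcal J$ is periodic, with mean at most $\frac\pi2R_0^2\le R_0$. ∎

*Proof of Theorem 2.* In (a), call the polynomial $F$ and put $D=\operatorname{div}F$. After multiplying by a monomial, $0\in Q$. We may also assume $\dim Q=n$. Otherwise, after a monomial change of coordinates, $F$ involves fewer variables. Projecting to these variables preserves transversality and does not increase $\mu_Q$.

By Lemma 5, it suffices to prove that a transverse curve $C\subset D$ has $\mu_Q(C)\gg n^{-23}$ in case (a), and $\mu_L(C)\gg n^{-35}$ in case (b).

In case (a), let $g$ be the support function of $Q-Q$. By John's theorem there is a Euclidean norm with $g\le\|\cdot\|_0\le\sqrt n\,g$. Since $-Q$ lies in a translate of $nQ$, we get
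$$h_{\|\cdot\|_0}\le\sqrt n\,(n+1)\,h_Q.\tag{10}$$
In case (b), let $\|\cdot\|_0^2$ be the Riemann form of $L$. In both cases Lemma 10 applies at every $\sigma$.

Put $R=\lceil264\,n^{3/2}\rceil$ and $\|\cdot\|=R\|\cdot\|_0$. In case (b), this is the norm attached to $R^2L$. Suppose that the hypothesis of §4 holds for this norm with some $\varepsilon\le1/(16n)$. Apply Proposition 6 to $\varphi=\mathbf 1_\Omega$.

If $x\in C_\infty$, $\|u\|\le1$ and $\|\xi\|\le3\sqrt n$, then the point $\theta+\xi$ of $T$ is within $\|\cdot\|_0$-distance $4\sqrt n/R\le1/(66n)$ of $x\in D$. So it lies in $\Omega$.

By Markov's inequality, $\|\xi\|\le3\sqrt n$ has probability at least $7/9$. By (2), $\|u\|\le1$ on a set of $\nu$-measure at least $3/4$. Therefore
$$\frac13=\frac79\cdot\frac34-\frac14\ll n^\gamma\varepsilon^{1/4}.$$
Thus every $\varepsilon$ for which the height hypothesis of §4 holds satisfies $\varepsilon\gg n^{-4\gamma}$.

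In case (a), by (10), the hypothesis holds for every $\varepsilon>R\sqrt n\,(n+1)\mu_Q(C)$. Hence $\mu_Q(C)\gg n^{-23}$. In case (b), it holds whenever $\varepsilon^2>R^2\mu_L(C)$. Hence $\mu_L(C)\gg n^{-35}$. ∎

## 8. Proof of Theorem 1

Fix $\mu_0>\mu(V)$ and a point $x_0\in V$ of height at most $\mu_0$. Translating $x_0$ to the identity takes $B$ to a group $G$ and takes $V$ to a transverse subvariety $W\subset G$. Degrees are unchanged.

In the abelian case, the parallelogram law gives $\mu_L(W)\le4\mu_0$.

In the toric case, identify $\mathbb G_m^n$ with $G$ by a map $t\mapsto(t^{b_1},\dots,t^{b_N})$. Put $Q=\operatorname{conv}(0,b_1,\dots,b_N)$ and $L=L_Q$. Choose $n$ of the $b_i$ with largest absolute determinant, and let $P$ be the sum of the corresponding segments $[-b_i,b_i]$. Cramer's rule gives $Q\subset P$. On a dense subset of $W$, every $t^{b_i}$ has height at most $2\mu_0$, so $h_P\le4n\mu_0$ there. Hence
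$$\mu_Q(W)\le\mu_{Q-Q}(W)\le8n\mu_0 .\tag{11}$$

**The bound in terms of $\omega$.** Let $D\supset W$ be a divisor of degree $\omega$, and put $\lambda=n\omega/\deg B$.

In the abelian case, the Riemann form of $D$ is semipositive, and its trace with respect to that of $L$ is $\lambda$. So $\lambda L-D$ is nef. Theorem 2(b) gives $4\lambda\mu_0\gg n^{-36}$, as required.

In the toric case, let $Q_D$ be the Newton polytope of an equation of $D$, normalized to contain $0$. Bernstein's theorem gives [PS, §2.1]
$$\omega=\operatorname{MV}(Q_D,Q,\dots,Q),\qquad\deg B=n!\operatorname{Vol}(Q).$$
Let $0\ne m\in Q_D$. Let $\tau|m|$ be the length of the longest chord of $Q$ parallel to $m$, and let $Q'$ be the projection of $Q$ to $m^\perp$. By monotonicity of mixed volumes,
$$\deg B\le n!\,\tau|m|\operatorname{Vol}_{n-1}(Q')=n\tau\operatorname{MV}([0,m],Q,\dots,Q)\le n\tau\omega .$$
Since $\tau m\in Q-Q$, this shows that $Q_D\subset\lambda(Q-Q)$. Theorem 2(a) and (11) give $8n\lambda\mu_0\gg n^{-24}$, as required.

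**The bound in terms of $\deg V$.** Let $c_n$ be the lower bound in Theorem 2. By the estimates for $\mu_L(W)$ above, it suffices to prove
$$\mu_L(W)\ge c_n/\lambda',\qquad\text{where }\lambda'=2n\,(\deg W/\deg G)^{1/k}.$$
Both sides scale linearly with $L$, so we may assume that $L$ is very ample.

Put $d=\dim W$, and let $W_\ell$ be a component of $[\ell]^{-1}W$. With $q$ as in §3, it is transverse and satisfies
$$\mu_L(W_\ell)=\mu_L(W)/q,\qquad\deg W_\ell\le q^k\deg W.$$

Put $j=\lceil\lambda' q\rceil$ and let $\ell\to\infty$. By Chardin's theorem [Ch], the Hilbert function of the closure of $W_\ell$ in degree $j$ is at most $\binom{j+d}{d}\deg W_\ell$. The Hilbert function of $\bar G$ is asymptotic to $j^n\deg G/n!$. Since $n!/d!\le n^k$, the latter is eventually larger.

So a nonzero section of $jL$ vanishes on $W_\ell$. Theorem 2 gives $j\,\mu_L(W)/q\ge c_n$, and the claim follows in the limit. Letting $\mu_0\to\mu(V)$ completes the proof. ∎

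## 9. Proof of Theorem 3

For a nonzero Laurent polynomial $f$ in two variables over $\overline{\mathbb Q}$, put
$$\hat h(f)=\sum_vn_v\,m_v(f).$$
Here $m_v$ is the logarithmic Mahler measure at an archimedean place, and the logarithm of the Gauss norm at a finite place. The function $\hat h$ is additive on products. It is nonnegative, by the product formula applied to a vertex coefficient.

Suppose that $f$ is irreducible with two-dimensional Newton polygon $Q$. Then its zero curve $C$ is transverse. On the toric surface of $Q$ we have $\bar L_Q^3=0$, and $f$ is a section of $L_Q$ whose divisor is $\bar C$. The measure $c_1(\bar L_Q)_v^2$ is $L_Q^2$ times Haar measure on the compact torus if $v$ is archimedean. Otherwise it is $L_Q^2$ times the Dirac mass at the Gauss point. So (I), (Z) and Theorem 2(a) give
$$\hat h(f)=\frac{\bar L_Q^2\cdot\bar C}{L_Q\cdot\bar C}\ge\mu_Q(C)\ge c\tag{12}$$
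for an absolute constant $c>0$.

Now let $F$ be as in the theorem. After a monomial change of coordinates and discarding unused variables, its Newton polytope has dimension $n\ge2$. The irreducible factors of $F$ over $\overline{\mathbb Q}$ are conjugate, so each has an $n$-dimensional Newton polytope. Thus no component of $Z=\{F=0\}$ is stable under a subtorus of positive dimension.

For $y\in\mathbb G_m^{n-2}$, put $F_y=F(\cdot,\cdot,y)$. Call $y$ *good* if $F_y$ is nonzero and has an irreducible factor with two-dimensional Newton polygon. We claim that every $y$ outside a proper closed subset is good.

For general $y$, the Newton polygon of $F_y$ is a fixed two-dimensional polygon. An irreducible factor of $F_y$ with one-dimensional Newton polygon defines a coset of a subtorus $H\subset\mathbb G_m^2\times\{1\}$. The edge directions of the fixed polygon leave only finitely many possibilities for $H$.

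For each such $H$, the union of the $H$-cosets in $Z$ is closed and $H$-stable. It contains no component of $Z$, so it has dimension at most $n-2$. Its projection to $\mathbb G_m^{n-2}$ has positive-dimensional fibres and is therefore not dense. This proves the claim.

If $y$ is a good torsion point, then $\hat h(F_y)\ge c$ by (12). The coefficients of $F_y$ are algebraic integers, so the finite places contribute at most $0$. Hence the average of $m(F_{y'})$ over the conjugates $y'$ of $y$ is at least $c$.

The good $\ell$-torsion points form a Galois-stable set. As $\ell\to\infty$, their proportion among all $\ell$-torsion points tends to one, so they equidistribute in $(S^1)^{n-2}$. The function $y\mapsto m(F_y)$ is upper semicontinuous and bounded above. Therefore
$$m(F)=\int_{(S^1)^{n-2}}m(F_y)\,dy\ \ge\ c.\qquad∎$$
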